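\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}.}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[The antiferromagnetic XY model on the kagome lattice]{The antiferromagnetic XY model on the kagome lattice: the Berezinskii--Kosterlitz--Thouless phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

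\keywords{Frustrated lattice systems, Fractional vortices, Spin stiffness, Gibbs states.}
\subjclass[2020]{82B20, 82B26, 60K35.}

\begin{abstract}
We prove that the antiferromagnetic XY model on the kagome lattice has a Berezinskii--Kosterlitz--Thouless phase. At low positive temperature, in every translation-invariant Gibbs state, the fractional vortices are bound in neutral clusters, the spin stiffness is positive, the phase of the tripled spin has the large-scale covariance of a free field up to a small relative error, and the correlations of the spin current decay algebraically. The ground states have positive entropy, and the proof uses no information on how the system chooses among them.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A planar antiferromagnet on a lattice made of triangles is frustrated. The three spins of a triangle do best by forming angles of $2\pi/3$, and they can do so with either handedness, or \emph{chirality}. The system therefore has two kinds of defects, chirality walls and vortices, and one wants to know which phases they produce. On the triangular lattice their energetics was determined by Bach, Cicalese, Kreutz, and Orlando. A wall costs energy proportional to its length~\cite{BCKO1}. Within one chirality phase a suitable auxiliary spin field carries a Dirichlet energy, and its vortices have a logarithmic cost~\cite{BCKO2}.

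This paper asks whether these spin waves and vortices still govern the system at positive temperature. We do so on the kagome lattice, which is the triangular lattice with a quarter of its sites removed. There, chirality walls can have zero energy, so no reduction to one chirality phase is available.

Let $\L$ be the triangular lattice generated by $(1,0)$ and $\frac12(1,\sqrt3)$. The kagome lattice $\K$ is the set of midpoints of its edges. Each closed triangle $T$ of $\L$ contains three sites $y_1,y_2,y_3$ of $\K$. For a spin field $u=e^{\iota\theta}\colon\K\to\mathbb S^1$ we set
\[
H=\sum_T h_T,\qquad h_T:=\tfrac12|u(y_1)+u(y_2)+u(y_3)|^2 .
\]
A \emph{bond} $b=(y,y')$ is an oriented pair of sites of one triangle. We write $\vec b:=y'-y$ and $\theta_b:=\theta(y')-\theta(y)$, and sums over bonds count each bond with one orientation. Up to a constant, $H=\sum_b\cos\theta_b$.

Modulo rotations, the ground states are the proper three-colourings of $\K$, which have positive entropy~\cite{Bax}. In all of them the tripled spin $u^3$ is constant. Let $\alpha(b)\in(-\pi,\pi]$ be the representative of $3\theta_b$ modulo $2\pi$. For a face $F$ of the kagome graph (a triangle or a hexagon), with counterclockwise boundary, let
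\[
q(F):=\frac1{2\pi}\sum_{b\in\partial F}\alpha(b)\in\Z .
\]
We call $F$ a \emph{vortex} if $q(F)\ne0$. In terms of $u$ its winding is $q(F)/3$.

Huse and Rutenberg~\cite{HR} predicted in 1992 that these fractional vortices bind at low temperature, producing a phase of the kind found by Berezinskii, Kosterlitz, and Thouless (BKT)~\cite{Ber,KT}. The prediction was developed in~\cite{CKP,Kor} and is supported by numerical work~\cite{Rzc,SZ}. It underlies proposals for superconductivity of charge $6e$ in kagome networks~\cite{PH,SZ}. The behaviour of the chiralities is less clear even heuristically. At zero temperature they are expected to be critical~\cite{HR}, and Korshunov~\cite{Kor} argues that they order below a temperature of about $10^{-4}$.

For the ferromagnetic XY model the BKT phase was established by Fr\"ohlich and Spencer~\cite{FS}. Other proofs are in~\cite{AHPS,vEL}, an extension to nematic couplings is in~\cite{Pla}, and much finer results have been obtained recently~\cite{OAI,PW}. These works rely on a dual height model with positive weights or on correlation inequalities. For the kagome antiferromagnet the dual weights change sign, Ginibre's inequalities are not available, and there is no Peierls condition. To our knowledge, no phase transition has been proved for it.

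To state the result, fix an inverse temperature $\beta$ and let $\la\,\cdot\,\ra$ denote expectation in a Gibbs state. For $A\in C_c^\infty(\R^2;\R^2)$ and $\e>0$ let $A_\e(b)$ be the line integral of $A$ along the segment $\e b$. The \emph{stiffness} is the response of the free energy to this slowly varying twist:
\begin{equation}\label{def:Ups}
\Upsilon_\e(A):=-\frac1\beta\frac{\dd^2}{\dd t^2}\Big|_{t=0}\log\Big\la\exp\Big(-\beta\sum_b\big[\cos(\theta_b-tA_\e(b))-\cos\theta_b\big]\Big)\Big\ra .
\end{equation}
Let $\Pi$ be the orthogonal projection of $L^2(\R^2;\R^2)$ onto gradients. Each $x\in\L$ is the centre of a hexagon, and the \emph{spin current} at $x$ is $J(x):=\sum_b\sin\theta_b\,\vec b$, the sum running over the six bonds of that hexagon. For $\psi\colon\K\to\R$, we let $\hat\psi$ be the piecewise affine interpolation whose value at the centre of a hexagon is the mean of the values at its corners.

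\begin{theorem}\label{thm:main}
There exist $\beta_0,c,C>0$ such that the following holds for every $\beta\ge\beta_0$ and every translation-invariant Gibbs state.
\begin{enumerate}[label=\roman*)]
\item \emph{(Vortex binding)} Almost surely the vortices can be partitioned, in a translation-covariant way, into finite clusters of total charge zero. For every $R\ge0$, a given face belongs to a cluster of diameter at least $R$ with probability at most $(\beta+R)^{-100}$.
\item \emph{(Stiffness)} For every $A\in C_c^\infty(\R^2;\R^2)$,
\[
\limsup_{\e\to0}\Big|\Upsilon_\e(A)-\frac{\sqrt3}4\|A-\Pi A\|_{L^2}^2\Big|\le C\,\frac{\log^2\beta}{\beta}\,\|A-\Pi A\|_{L^2}^2 .
\]
\item \emph{(Spin waves)} There is a real lifting $\psi$ of $u^3=e^{\iota\psi}$ with stationary increments, whose increment on each bond $b$ equals $\alpha(b)$ with probability at least $1-\beta^{-100}$, such that for every $\varphi\in C_c^\infty(\R^2)$ with zero integral
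\[
\limsup_{\e\to0}\bigg|\beta\Big\la\Big(\int\hat\psi\big(\tfrac x\e\big)\varphi(x)\,\dd x\Big)^2\Big\ra-12\sqrt3\,\|\varphi\|_{\dot H^{-1}}^2\bigg|\le C\,\frac{\log\beta}{\sqrt\beta}\,\|\varphi\|_{\dot H^{-1}}^2 .
\]
\item \emph{(Algebraic decay)} For all sufficiently large integers $t$, the vertical component $J_2$ of the current satisfies
\[
\frac{c}{\beta t^2}\le-\big\la J_2(0)\,J_2(\sqrt3\,t\,e_2)\big\ra\le\frac Ct .
\]
\end{enumerate}
\end{theorem}

The temperature is fixed while $\e\to0$, and all limits of periodic boundary conditions are covered. For small $\beta$ the Gibbs state is unique and has exponentially decaying correlations~\cite[Chapter~8]{Geo}. Then $\Upsilon_\e$ converges to a form $\int A\cdot MA$ with a constant matrix $M$, and $M=0$ because $\Upsilon_\e$ vanishes on gradients. Each of ii) and iv) thus proves a phase transition. The constant $\sqrt3/4$ is the one used in~\cite{Kor} to predict the transition temperature. By iii), the mean phases in two neighbouring discs of radius $R$ differ by $O(\beta^{-1/2})$, however large $R$ is.

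One part of the physical picture is not proved here: we obtain no pointwise power-law lower bound for $\la u(y)^3\,\overline{u(y')}^3\ra$. We also make no claim about chirality order or about the nature of the transition.

We now describe the proof. Vortices are removed scale by scale, and one must show that the small neutral clusters do not screen the remaining charges. This is usually done with a convergent expansion, which we cannot expect here because the chiralities may be critical. Our replacement is the observation that the phase gradient, the polarization of the clusters, and the nonlinear part of the current are all \emph{vectors}.

The lines of $\L$ are mirrors of the model, with normals $n_1,n_2,n_3$. The component $n_1\cdot a$ of a vector is odd under the first family of reflections, so its sums over rows behave like increments of a martingale. Since $n_1=-n_2-n_3$, each row sum is in turn a sum of odd terms for the two other families. Consequently every local vector observable fluctuates no more than white noise, whatever the chiralities do (Propositions~\ref{prop:L2} and~\ref{prop:annulus}).

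The estimate in a single direction is a form of the forward--backward martingale decomposition of Lyons and Zheng~\cite{LZ}, self-normalized as in~\cite{dlP}. The outcome plays the role of the infrared bound of~\cite{FSS}. Several families of mirrors are also combined, for two-point functions, in~\cite{AD}. Once screening is controlled, an isolated charge is excluded by its logarithmic cost on an empty annulus. This is a probabilistic counterpart of the ball construction of~\cite{Jer,San} used in~\cite{BCKO2}.

Section~\ref{sec:mirror} shows that the mirror symmetries are inherited by the Gibbs states. Section~\ref{sec:vector} contains the estimates for vectors, and the last two sections prove Theorem~\ref{thm:main}.

\section{Notation and preliminary results}

\subsection*{Mirrors}
Let $n_1=e_2,n_2,n_3$ be unit vectors with sum zero, and let $s_i(x):=\frac2{\sqrt3}\,n_i\cdot x$. The lines $\{s_i=k\}$, $k\in\Z$, are the \emph{mirrors} of direction $i$. They cut the plane into the triangles of $\L$. The reflections in them generate a group $\W$, which preserves $H$ and contains the translations by $\sqrt3\,n_i$.

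Unless stated otherwise, distances refer to the norm $\|x\|:=\max_i|s_i(x)|$, and $B_R(x)$ is the closed ball of this norm. A \emph{segment of length $\rho$} is a set of $\rho$ consecutive points of $\L$ on a mirror. We write $(a_1,a_2)^\perp=(-a_2,a_1)$.

\subsection*{Gibbs states}
A Gibbs state is \emph{periodic} if it is invariant under $w\L$ for some integer $w\ge1$, and \emph{translation-invariant} if one can take $w=1$. For a finite set of sites $\Lambda$, let $\gamma_\Lambda$ be the Gibbs measure with free boundary conditions, and let $|\partial\Lambda|$ be the number of triangles with sites both in and out of $\Lambda$. By the DLR equations, the marginal $\nu_\Lambda$ of any Gibbs state satisfies
\begin{equation}\label{eq:area}
e^{-C\beta|\partial\Lambda|}\le\frac{\dd\nu_\Lambda}{\dd\gamma_\Lambda}\le e^{C\beta|\partial\Lambda|}.
\end{equation}
In particular we may ignore Lebesgue null sets of configurations, such as $\{\alpha(b)=\pi\}$.

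\subsection*{Forms}
A \emph{form} is an antisymmetric function $\gamma$ on bonds. We let $\curl\gamma(F)$ be its counterclockwise sum around $F$, and we identify faces with their centres. Every bond belongs to exactly one hexagon. Summing over the hexagon centred at $x\in\L$, we set
\[
\vec\gamma(x):=\sum_b\gamma(b)\,\vec b,\qquad|\gamma|(x):=\sum_b|\gamma(b)| .
\]
The faces to the left and to the right of $b$ satisfy $F_b^l-F_b^r=\frac2{\sqrt3}\vec b^{\,\perp}$. Hence, for $g\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:parts}
\begin{split}
\sum_Fg(F)\curl\gamma(F)&=\sum_b\gamma(b)\big(g(F_b^l)-g(F_b^r)\big)\\
&=-\frac2{\sqrt3}\sum_x\nabla^\perp g(x)\cdot\vec\gamma(x)+O\Big(\sum_x|\gamma|(x)\sup_{B_1(x)}|\nabla^2g|\Big).
\end{split}
\end{equation}

A \emph{vector observable of range $r\in\mathbb N$} is a family $a(x)$, $x\in\L$, of bounded $\R^2$-valued functions with two properties: $a(x)$ depends only on the spins in $B_r(x)$, and $n_i\cdot a(x)$ changes sign when the spin field is reflected in the mirror of direction $i$ through $x$, for $i=1,2,3$. A form depending on the spins is \emph{covariant} if it commutes with all symmetries of $\L$. If $\gamma$ is covariant, bounded, and local, then $\vec\gamma$ is a vector observable.

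\subsection*{The energy of one triangle}
Orient the bonds of a triangle $T$ cyclically. Near the zero set of $h_T$ we have $\theta_b=\pm\frac{2\pi}3+\frac13\alpha(b)$, with one sign for the three bonds. Moreover $\sum_b\alpha(b)=0$ there, and $h_T$ is comparable to $\sum_b\alpha(b)^2$. Let $j(b):=\sin\theta_b$, and let $\kappa(b)$ be the mean of $j$ over the three oriented bonds of $T$. Taylor expansion near the zero set, and boundedness away from it, give
\begin{equation}\label{eq:taylor}
|\alpha(b)|\le C\sqrt{h_T},\qquad\big|j(b)-\kappa(b)+\tfrac16\alpha(b)\big|\le Ch_T .
\end{equation}

\section{Mirror symmetry of Gibbs states}\label{sec:mirror}

The usual source of reflection positivity is a torus, but here no torus is adapted to all three directions. We work in infinite volume instead.

\begin{proposition}\label{prop:markov}
At any $\beta>0$, every periodic Gibbs state is $\W$-invariant. Moreover, given the spins on a mirror, the spins on its two sides are independent.
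\end{proposition}

Such a global Markov property can fail for general Gibbs states~\cite{Kes}. Its relation with entropy, which underlies Lemma~\ref{lem:fold}, goes back to~\cite{GKS}. Reflection positivity of stationary Gibbs states of the sphere models on $\Z^3$ is proved in~\cite{Rot}, using that two layers of spins determine the state. We use a different argument: a broken mirror symmetry would produce more Gibbs states than~\eqref{eq:area} allows. In this section constants may depend on $\beta$ and on the state.

Fix an integer $w\ge1$ and a direction $i$. The \emph{$w$-strip} of index $k$ is $\{wk\le s_i\le w(k+1)\}$, and the \emph{$w$-triangles} are the triangles of $w\L$. Let $g\colon\Z\to\Z$ be a path with $g(0)=0$ and increments $\pm1$. Its \emph{fold} $\Phi\colon\R^2\to\R^2$ moves points parallel to $n_i$, sends $\{s_i=wk\}$ to $\{s_i=wg(k)\}$, and is an isometry on each $w$-strip. It is a translation by a vector of $w\L$ where $g$ increases. It is a reflection on the other strips, which we call \emph{pleats}.

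\begin{lemma}\label{lem:fold}
Let $\nu$ be a periodic Gibbs state and let $g$ have periodic increments. There is a periodic Gibbs state $\Phi^*\nu$ under which, on each $w$-strip, $u$ has the law that $u\circ\Phi$ has under $\nu$. If $g$ is the identity, we can also require that two adjacent $w$-strips be independent given the line between them.
\end{lemma}

\begin{proof}
We only look at spins in the column $\{|n_i^\perp\cdot x|\le N\}$, which $\Phi$ preserves. Let $S_k$ and $X_k$ be the spins in the $k$-th strip and on its lower boundary. With entropies taken under $\nu$ and relative to the uniform measure, let
\[
a_k:=\Ent(S_k)-\tfrac12\Ent(X_k)-\tfrac12\Ent(X_{k+1})-\beta\,\nu(\text{energy of }S_k).
\]
Each term is $O(N)$ by~\eqref{eq:area}, and $a_k$ is periodic in $k$ with a period independent of $N$.

Let $\Lambda$ consist of the strips $0,\dots,N-1$, and let $Z$ be the partition function of $\gamma_\Lambda$. Given any path $g$, glue the laws of $u\circ\Phi$ on these strips into a Markov chain $P_g$. Its relative entropy is
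\[
D(P_g\,|\,\gamma_\Lambda)=\log Z-\sum a_k+O(N),
\]
where the sum runs over the $N$ strips traversed by $g$, with multiplicity. Since $D\ge0$, a path oscillating across one strip gives $a_k\le N^{-1}\log Z+O(1)$ for every $k$. The Markov chain maximizes entropy among laws with the given marginals on strips, so $D(P_{\rm id}\,|\,\gamma_\Lambda)\le D(\nu_\Lambda\,|\,\gamma_\Lambda)=O(N)$. By periodicity, $a_k=N^{-1}\log Z+O(1)$ for every $k$. Hence $D(P_g\,|\,\gamma_\Lambda)=O(N)$ for every $g$.

Average the translates of $P_g$ under a lattice of common periods, over those that place the origin in $\Lambda$, and let $\Phi^*\nu$ be a weak limit point. It is periodic and has the required marginals. It is a Gibbs state by the usual proof of the variational principle~\cite[Section~15.4]{Geo}. Indeed, conditional relative entropy is superadditive over separated boxes, and the total is $o(|\Lambda|)$, so the DLR equation holds up to $o(1)$ in most translates of a given box. If $g$ is the identity, the conditional independence passes to the limit, because conditional expectations given a long piece of a line converge in $L^2(\nu)$ to those given the whole line.
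\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:markov}]
\step1 (Reduction) Let $\nu$ be a Gibbs state invariant under $w\L$. Let $f$ be a continuous function of the spins in a $w$-triangle $\Delta$, and let $\vartheta$ be the reflection in a side of $\Delta$. We shall prove that
\begin{equation}\label{eq:claim}
\nu(f\circ\vartheta)=\nu(f).
\end{equation}
Since $w$ may be large and the origin may be moved, this gives $\nu(f\circ\vartheta)=\nu(f)$ for every local $f$ supported on one side of the mirror of $\vartheta$. Any reflection is a product of three reflections in parallel mirrors, each far from the current support. So all periodic Gibbs states are $\W$-invariant.

Next, let $F,G$ be continuous local functions on the two sides of a mirror, and let $X$ denote the spins on it. Put the origin on the mirror, take $w$ large, and let $\nu'$ be given by Lemma~\ref{lem:fold} with $g$ the identity. A translation $\tau\in\W$ moves the support of $FG$ into one $w$-strip. As $\nu$ and $\nu'$ are both $\W$-invariant,
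\[
\nu\big(\nu(F|X)\,\nu(G|X)\big)=\nu'(FG)=\nu'(FG\circ\tau)=\nu(FG\circ\tau)=\nu(FG).
\]
This is the Markov property.

\step2 (Random pleats) Suppose that~\eqref{eq:claim} fails. We may assume that $\vartheta$ has direction $1$, that $\nu(f)=0$, and that $\nu(f\circ\vartheta)=1$. Let $m$ be a large integer, $p$ small, and $L$ very large. Let $I$ be a multiple of $m$ with $\eta/2\le Ip\le\eta$, where $\eta>0$ is a small constant depending only on $\sup|f|$. Constants $c,C$ will not depend on $m,p,L$.

Take independent Bernoulli variables $\xi_{t,k}$ with mean $p$, for $1\le t\le2I$ and $k\in\Z$. Let $\Phi_t$ be the fold whose pleats are the strips $k$ with $\xi_{t,k}=1$, in direction $1$ for odd $t$ and in direction $2$ for even $t$. Folds map $B_{wL}(0)$ into itself, and on this ball they depend only on the $\xi_{t,k}$ with $|k|\le L$. Extending these variables periodically, we get a Gibbs state $\nu_\xi:=\Phi_1^*\cdots\Phi_{2I}^*\nu$. Let $\E$ denote expectation over $\xi$ and over $u$ with law $\nu_\xi$.

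Let $x$ run over the translates of $\Delta$ by $w\L$ inside $B_{wL}(0)$, and let $Y_x$ be the corresponding translate of $f$. Follow $x$ under $\Phi_1,\Phi_2,\dots$ At each step it lies in a pleat with probability $p$, independently of the past. We have $\nu_\xi(Y_x)=0$ if this never happens, and $\nu_\xi(Y_x)=1$ if it happens exactly once, at an odd step. For odd $t$, let $k_t(x)$ be the index of the strip containing the image of $x$ just before step $t$, and set
\[
U_{t,k}:=\frac1L\sum_{x\,:\,k_t(x)=k}Y_x,\qquad d_{t,k}:=U_{t,k}-U_{t,k+1}.
\]
Sums over $t$ below are over odd steps. For small $\eta$,
\begin{equation}\label{eq:signal}
\E\sum_{t,k}\xi_{t,k}d_{t,k}=\frac1L\sum_{t,x}\E\big[Y_x(\xi_{t,k_t(x)}-\xi_{t,k_t(x)-1})\big]\ge\frac1L\sum_{t,x}p(1-C\eta)\ge cL .
\end{equation}

Let $b_t(y)$ be the number of $x$ whose image before step $t$ is the $w$-triangle $y$. If two strips at distance $k$ have the same image under a fold, then at least $k/2$ of the $k+1$ strips from one to the other are pleats. So the expected number of strips with the same image as a given one, itself included, is at most $1+Cp$. By Cauchy--Schwarz and induction,
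\begin{equation}\label{eq:mult}
\E\sum_yb_t(y)^2\le C(1+Cp)^{2I}L^2\le CL^2 .
\end{equation}
Thus $|d_{t,k}|$ is bounded by a function $B_{t,k}$ of the variables of earlier steps, with $\E\sum_kB_{t,k}^2\le CL$. It follows that $\E\sum\xi_{t,k}(|d_{t,k}|-K)_+\le CL/K$. For a fixed large $K$, the truncations $\bar d_{t,k}:=\min\{|d_{t,k}|,K\}$ therefore satisfy $\E\sum\xi_{t,k}\bar d_{t,k}\ge cL$.

\step3 (Entropy bound) For $\lambda>0$ let
\[
V:=\sum_{t,k}\big[\lambda\xi_{t,k}\bar d_{t,k}-p(e^{\lambda\bar d_{t,k}}-1)\big].
\]
If $u$ is independent of $\xi$, then $e^V$ has mean at most $1$, as one sees by integrating out the steps in reverse order. By~\eqref{eq:area}, the law $\nu_\xi$ has density at most $e^{CL}$ with respect to $\nu$ on $B_{wL}(0)$. Jensen's inequality gives $\E V\le CL$, whence
\begin{equation}\label{eq:contr}
c\lambda L\le CL+\lambda e^{\lambda K}p\,\E\sum_{t,k}|d_{t,k}| .
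\end{equation}
In Step 4 we show that
\begin{equation}\label{eq:bessel}
\E\sum_{t,k}|d_{t,k}|\le\big(Cm^{-1/2}+o(1)\big)IL,
\end{equation}
where $o(1)\to0$ as $p\to0$ for fixed $m$, and $L$ is large in terms of $p$. Choosing in turn $\lambda$, $m$, and $p$ then contradicts~\eqref{eq:contr}.

\step4 (Proof of~\eqref{eq:bessel}) The even steps shear the strips of direction $1$, and this makes strips of different steps almost orthogonal. Split the steps into $I/m$ blocks. Fix a block, rename its steps $1,1',\dots,m,m'$, and condition on the variables of earlier blocks. Let $b$ be the multiplicity at the start of the block. Let $W(y)$ be the sum of the $Y_x$ over the $x$ whose image is then $y$, so that $|W|\le Cb$.

Label the $w$-triangles by their strip indices in directions $1$ and $2$; there are two triangles per label. Partition the labels into boxes $Q$ of size $mh\times N$, where $N:=\lfloor h/p\rfloor$ and $h$ is a large integer depending on $m$. In a box use coordinates $0\le a<mh$ and $0\le r<N$, and fix a triangle $y_0$ with coordinates $(0,0)$. Let $\zeta_{i,r}$ be the variable, at step $i'$, of the strip $r$ places above the current image of $y_0$. These are independent Bernoulli variables. Put $\sigma_i(r):=\sum_{l<i}\sum_{0\le r'<r}\zeta_{l,r'}$.

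Fix $y$ with coordinates $(a,r)$, and let $B:=p^{-1/4}$. With probability $1-o(1)$ the following hold:
\begin{itemize}
\item $\sigma_{m+1}(N)\le B$;
\item $\zeta_{i,r'}=0$ for all $i$, whenever $r'=0$ or $r-2B\le r'\le r$;
\item no unprimed step has a pleat within $mh+B$ strips of the image of $y_0$.
\end{itemize}
Then the unprimed steps translate $y$ and $y_0$ by the same vector, and each primed pleat between them changes their relative coordinates by $(1,-2)$. So, before step $i$, the image of $y$ lies $a+\sigma_i(r)$ strips above that of $y_0$.

Since $\sum_yb(y)\le CL^2$, the exceptional triangles contribute $o(1)mL^2$ to the expected value of $L\sum_{i,k}|d_{i,k}|$. Up to this error and a shift of $k$, the contribution of $Q$ to $Ld_{i,k}$ is
\[
D_i(k):=\sum_{r<N}\big[W(k-\sigma_i(r),r)-W(k+1-\sigma_i(r),r)\big],
\]
where $W$ is restricted to $Q$ and summed over the two triangles of each label. By Plancherel's theorem in $k$,
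\[
\sum_{i,k}D_i(k)^2\le C\,\Gamma\sum_Qb^2,\qquad\Gamma:=4N+2\sum_{l<i}\sup_\omega|P_{il}(\omega)| .
\]
Here $P_{il}(\omega):=(1-e^{\iota\omega})\sum_{r<N}e^{\iota\omega\sigma(r)}$ with $\sigma:=\sigma_i-\sigma_l$. Indeed, $\Gamma$ bounds the norm of the Gram matrix of the vectors $\big((1-e^{\iota\omega})e^{\iota\omega\sigma_i(r)}\big)_{r<N}$.

Now $\sigma$ is a random walk whose steps have characteristic function $\phi=(1-p+pe^{\iota\omega})^{i-l}$, and $|1-\phi|\ge\frac p2|1-e^{\iota\omega}|$ for small $p$. The sequence $e^{\iota\omega\sigma(n)}-(\phi-1)\sum_{r<n}e^{\iota\omega\sigma(r)}$ is a martingale. Burkholder's inequality gives $\E|P_{il}(\omega)|^4\le C_mh^2p^{-4}$. A trigonometric polynomial of degree $n\ge1$ satisfies $\|P\|_\infty\le Cn^{1/4}\|P\|_4$, and here $n\le\sigma(N)+1$. By H\"older's inequality, $\E\sup_\omega|P_{il}|\le C_mh^{3/4}/p$. Hence $\E\Gamma\le5N$ if $h$ is large.

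Each $D_i$ is supported on at most $mh+\sigma_m(N)+1$ points, a number with mean at most $3mh$. By Cauchy--Schwarz,
\[
\E\sum_{i,k}|D_i(k)|\le C\,(m\cdot mhN)^{1/2}\Big(\sum_Qb^2\Big)^{1/2}.
\]
At most $CL^2/(mhN)$ boxes meet the support of $b$. Summing over them and using~\eqref{eq:mult}, we get $Cm^{1/2}L^2$. Dividing by $L$ and summing over the blocks gives~\eqref{eq:bessel}.
\end{proof}

\section{Estimates for vector observables}\label{sec:vector}

From now on $\beta\ge2$, we fix a translation-invariant Gibbs state, and constants do not depend on $\beta$ or on the state.

Let $F\ge0$ be a bounded function of the spins in a closed strip between two mirrors of direction $i$. We define
\[
\|F\|_i:=\sup\la f\,F\,g\ra,
\]
where $f$ and $g$ are functions of the spins on the two boundary lines with $\la f^2\ra=\la g^2\ra=1$. This is the norm of the operator $K_Fg:=\la Fg\,|\,\text{lower line}\ra$. It is monotone and subadditive in $F$, and $\la F\ra\le\|F\|_i$. By the Markov property it does not increase when the strip is enlarged, and it is submultiplicative for functions on parallel strips with disjoint interiors.

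If $F^{(0)}=F,F^{(1)},\dots$ are the successive mirror images of $F$ in the strips above, then
\begin{equation}\label{eq:dissem}
\|F\|_i=\lim_{N\to\infty}\Big\la\prod_{k<2N}F^{(k)}\Big\ra^{1/2N}.
\end{equation}
Indeed, the expectation equals $\la1,(K_FK_F^*)^N1\ra$. The operator $K_FK_F^*$ is positive semidefinite and preserves nonnegative functions, so $\la g,(K_FK_F^*)^Ng\ra\le\|g\|_\infty^2\la1,(K_FK_F^*)^N1\ra$ for bounded $g$. The spectral theorem gives~\eqref{eq:dissem}, which is the multiple reflection bound of~\cite[Section~10.5]{GJ}.

For an event $E$ depending on the spins in $B_R(x)$, with $x\in\L$ and $R\in\mathbb N$, we use the strips $\{|s_i-s_i(x)|\le R\}$ and set $z(E):=\max_i\|1_E\|_i$. This is subadditive and bounds the probability of $E$.

\begin{lemma}\label{lem:turn}
We have $z(E)\le\min_i\|1_E\|_i^{1/2}$.
\end{lemma}

\begin{proof}
Let $i'\ne i$, and write~\eqref{eq:dissem} for $1_E$ in direction $i'$. The even-numbered copies are translates of $E$. From one to the next, $s_{i'}$ changes by $4R$ and $s_i$ by $2R$. They therefore lie in strips of direction $i$ with disjoint interiors, and the expectation is at most $\|1_E\|_i^N$.
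\end{proof}

The next lemma is a chessboard estimate in the sense of~\cite{FILS}, obtained without a torus.

\begin{lemma}\label{lem:chess}
For all $\delta>0$ and $i$, we have $\|1_{\{h_T\ge\delta\}}\|_i\le C\beta^{3/4}e^{-\beta\delta}$. In particular, $\la h_T^2\ra^{1/2}\le C\beta^{-1}\log\beta$.
\end{lemma}

\begin{proof}
For a finite set $S$ of triangles, let $\pi(S)$ be the probability that $h_T\ge\delta$ on all of $S$. Let $|\partial S|$ be the number of boundary edges of $S$. Condition on all spins except the at most $\frac32|S|$ spins on interior edges. Bound the conditional partition function from below by keeping these spins within $\beta^{-1/2}$ of a fixed ground state. This gives
\begin{equation}\label{eq:perimeter}
\pi(S)\le z^{|S|}K^{|\partial S|}\quad\text{for all }S,
\end{equation}
with $z=C\beta^{3/4}e^{-\beta\delta}$ and $K=e^{5\beta}$.

Suppose that~\eqref{eq:perimeter} holds for some $K\ge1$. Given $S$, choose $i$ so that at least a third of its boundary edges lie on mirrors of direction $i$. Cut $S$ into pieces $S_k$ along these mirrors. In the union of the successive mirror images of $S_k$, the edges on the mirrors become interior edges, except at the two ends. By~\eqref{eq:dissem}, the event associated with $S_k$ has norm at most $z^{|S_k|}K^{e_k}$, where $e_k$ counts its boundary edges of the two other directions. Since $\sum_ke_k\le\frac23|\partial S|$, submultiplicativity gives~\eqref{eq:perimeter} with $K^{2/3}$ in place of $K$. Iterating, we may take $K=1$. We conclude by~\eqref{eq:dissem}.
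\end{proof}

\begin{lemma}\label{lem:odd}
Consider finitely many strips of direction $i$ with disjoint interiors, each symmetric about a mirror. Let $F_t$ be a bounded function of the spins in the $t$-th strip which is odd under the reflection in its mirror. Then
\[
\Big\|\exp\sum_t(F_t-F_t^2)\Big\|_i\le1,\qquad\Big\la\Big(\sum_tF_t\Big)^2\Big\ra\le2\sum_t\la F_t^2\ra .
\]
\end{lemma}

\begin{proof}
For the first bound it suffices to treat one strip. Let $X$ be the spins on its central mirror, which the reflection fixes. Given $X$, the law of $F$ is symmetric, so
\[
\la e^{2F-2F^2}|X\ra=\la\cosh(2F)e^{-2F^2}|X\ra\le1 .
\]
If $f,g$ depend on the two boundary lines, they are independent given $X$. Two applications of Cauchy--Schwarz give
\[
\la f\,e^{F-F^2}g\ra\le\big\la\la f^2g^2|X\ra^{1/2}\big\ra=\big\la\la f^2|X\ra^{1/2}\la g^2|X\ra^{1/2}\big\ra\le\la f^2\ra^{1/2}\la g^2\ra^{1/2}.
\]
For the second bound, replace $F_t$ by $\lambda F_t$ and expand the expectation to second order in $\lambda$.
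\end{proof}

We now combine the three directions.

\begin{proposition}\label{prop:L2}
If $a$ is a vector observable of range $r$ and $f\colon\L\to\R^2$ has finite support, then
\[
\Big\la\Big(\sum_xf(x)\cdot a(x)\Big)^2\Big\ra\le Cr^2\,\sup_x\la|a(x)|^2\ra\,\sum_x|f(x)|^2 .
\]
\end{proposition}

\begin{proof}
Split $\L$ into the $4r^2$ cosets of $2r\L$, and use $f\cdot a=\frac23\sum_i(n_i\cdot f)(n_i\cdot a)$. It suffices to bound, with a constant independent of $r$, a sum $\sum_x\phi(x)\,n_1\cdot a(x)$ with $\phi$ supported on one coset. Write it as $\sum_tF_t$, where
\begin{equation}\label{eq:rows}
F_t=-F_t^{(2)}-F_t^{(3)},\qquad F_t^{(i)}:=\sum_{x\,:\,s_1(x)=t}\phi(x)\,n_i\cdot a(x).
\end{equation}
Lemma~\ref{lem:odd} applies to the $F_t$ in direction $1$. The points of the coset in one row have values of $s_2$ at least $2r$ apart, and likewise for $s_3$. So the lemma also applies to the individual terms of $F_t^{(i)}$, in direction $i=2,3$. Combining the two applications gives the bound.
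\end{proof}

To exclude isolated vortices we need a version with exponentially small probabilities, for test functions spread over many scales.

\begin{proposition}\label{prop:annulus}
Let $a$ be a vector observable of range $r$, let $y\in\L$, and let $R\ge\max\{r,\rho,2\}$, with $R,\rho\in\mathbb N$. Let $f$ be supported in $B_R(y)$, with $|f(x)|\le(\rho+\|x-y\|)^{-1}$. For $v>0$ and $\tau\ge\log R$, let $E$ be the event that
\begin{itemize}
\item the mean of $|a|^2$ is at most $v^2$ on every segment of length $\rho$ in $B_R(y)$, and
\item $|\sum_xf(x)\cdot a(x)|>C_0r^2v\tau$.
\end{itemize}
If the universal constant $C_0$ is large enough, then $z(E)\le Cr^2e^{-\tau/2}$, relative to $B_{2R}(y)$.
\end{proposition}

\begin{proof}
Let $y=0$, and split the sum as in the previous proof into $12r^2$ sums of the form $\sum_tF_t$, with $F_t$ as in~\eqref{eq:rows}. Call an event \emph{negligible} if it has norm at most $e^{-\tau}$ in some direction. By Lemma~\ref{lem:turn}, it suffices to prove that $|\sum_tF_t|\le Cv\tau$ when the first condition holds, outside four negligible events.

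By Lemma~\ref{lem:odd}, the two events $\{\sum_t(\pm F_t/v-F_t^2/v^2)\ge\tau\}$ are negligible. Outside them,
\[
\Big|\sum_tF_t\Big|\le v\tau+v^{-1}\sum_tF_t^2 .
\]
So it is enough to show that $\sum_t(F_t^{(2)})^2\le Cv^2\tau$ outside one negligible event. The same argument applies to $F_t^{(3)}$.

Let $L_k:=2^k\rho$. Group the rows into $I_0:=\{|t|<\rho\}$ and $I_k:=\{L_{k-1}\le|t|<L_k\}$; at most $C\log R$ groups are needed. Choose independently a uniform row $t_k\in I_k$ and a standard Gaussian variable $g_k$ for each $k$. Let $x_{k,s}$ be the point with $s_1=t_k$ and $s_2=s$. For a small constant $c_0$, put
\[
G_s:=\frac{c_0}v\sum_kg_kL_k^{1/2}\phi(x_{k,s})\,n_2\cdot a(x_{k,s}),\qquad\mathcal V:=\E_{t,g}\exp\sum_s(G_s-G_s^2).
\]
By Lemma~\ref{lem:odd} and convexity, $\|\mathcal V\|_2\le1$. Thus $\{\mathcal V\ge e^\tau\}$ is negligible.

We bound $\mathcal V$ from below. We have $|\phi(x_{k,s})|\le C/(L_k+|s|)$. The numbers
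\[
p_k(s):=\min\Big\{\frac{L_k}{\rho+|s|},\frac{\rho+|s|}{L_k}\Big\}^{1/2}
\]
satisfy $\sum_kp_k(s)\le C$. By Cauchy--Schwarz,
\[
G_s^2\le\frac{Cc_0^2}{v^2}\sum_kg_k^2\,\omega_k(s)\,|a(x_{k,s})|^2\,1_{\{x_{k,s}\in B_R(0)\}},\qquad\omega_k(s):=\frac{L_k}{(L_k+|s|)^2p_k(s)} .
\]
Each weight $\omega_k$ has bounded sum and varies by a bounded factor on intervals of length $\rho$. The first condition therefore gives $\sum_sG_s^2\le\frac12\sum_kg_k^2$, if $c_0$ is small. On the other hand, $\sum_sG_s=\frac{c_0}v\sum_kg_kL_k^{1/2}F^{(2)}_{t_k}$. Computing the Gaussian integrals, and then using Jensen's inequality in the $t_k$ together with $|I_k|\le2L_k$, we obtain
\[
\mathcal V\ge\E_t\prod_k2^{-1/2}\exp\Big(\frac{c_0^2L_k}{4v^2}\big(F^{(2)}_{t_k}\big)^2\Big)\ge R^{-C}\exp\Big(\frac{c_0^2}{8v^2}\sum_t\big(F_t^{(2)}\big)^2\Big).
\]
Since $\tau\ge\log R$, the required bound holds on $\{\mathcal V<e^\tau\}$.
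\end{proof}

\section{Proof of Theorem~\ref{thm:main}-{\normalfont\em i)}}

Set
\[
M:=800^2,\qquad r_0:=\lceil\beta\rceil,\qquad r_k:=r_{k-1}^{50},\qquad d_k:=r_{k-1}^3 .
\]
We shall fix a small $\delta>0$ and then take $\beta$ large. Constants may depend on $M$, but not on $\delta$, $\beta$, or the scale.

\subsection*{Cluster construction}
Let $S_0$ be the set of vortices. Given $S_{k-1}$, join its points when they are at distance at most $d_k$. A connected component is a \emph{cluster of order $k$} if its total charge is zero and its diameter is at most $2Md_k$. We obtain $S_k$ by deleting these clusters from $S_{k-1}$.

For a cluster $K$ of order $k$, consider the integer-valued forms $n$ with $\curl n=q1_K$, supported on bonds whose midpoints are within $3Md_k$ of $K$. Such forms exist, as one sees by joining opposite charges by paths of faces. Let $n_K$ be the one that minimizes $\sum_bn(b)^2(2+\cos\theta_b)$.

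The minimizer is almost surely unique. Indeed, the functions $2+\cos\theta_b$ are analytic and linearly independent, so two minimizers $n,n'$ almost surely satisfy $|n|=|n'|$ on every bond. If $n\ne n'$, then $(n+n')/2$ is admissible and strictly better.

We define
\[
\alpha_0:=\alpha,\qquad\alpha_k:=2\pi\sum_{K\text{ of order }k}n_K\quad(k\ge1).
\]
These forms are covariant, and
\begin{equation}\label{eq:curl}
\curl\Big(\alpha_0-\sum_{l=1}^k\alpha_l\Big)=2\pi q1_{S_k}.
\end{equation}
The form built from paths has cost at most $Cd_k^6$, and clusters of order $k$ are at mutual distance greater than $d_k$. Hence $|\alpha_k(b)|\le Cd_k^3$. By induction, $\vec\alpha_k$ is a vector observable of range $\ell_k:=11Md_k$ for $k\ge1$, while $\vec\alpha_0$ has range $\ell_0:=1$.

\subsection*{Bad points}
Let $v_0:=C_1\sqrt\delta$, with $C_1$ a large constant, and let $v_l:=r_{l-1}^{-14}$ for $l\ge1$. At the scale $k\ge1$ we use the radii
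\[
\rho:=r_{k-1}^2,\qquad\rho_i:=\rho\,r_{k-1}^{i/(2M+1)}\quad(0\le i\le2M+1),\qquad R:=2d_k .
\]
For $y\in\L$ and $0\le i\le2M$, let $g_{y,i}$ be a smooth truncated logarithm. It equals $1$ on the Euclidean disc of radius $\rho_i$ about $y$, it vanishes outside the disc of radius $\rho_{i+1}$, and
\begin{equation}\label{eq:test}
|\nabla^ng_{y,i}(x)|\le\frac{C}{(\rho+\|x-y\|)^n\log r_k},\qquad n=1,2 .
\end{equation}
For $0\le l<k$, let $E_{y,i,l}$ be the event of Proposition~\ref{prop:annulus} with
\[
a=\vec\alpha_l,\qquad f=c(\log r_k)\nabla^\perp g_{y,i},\qquad v=v_l,\qquad\tau=1000\log r_k .
\]

A point $x\in\L$ is \emph{$0$-bad} if $h_T\ge\delta$ for some triangle $T$ containing it. For $k\ge1$ it is \emph{$k$-bad} if one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $B_{r_k}(x)$ contains $M$ points that are $(k-1)$-bad and at mutual distances greater than $8r_{k-1}$;
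\item $E_{y,i,l}$ occurs for some $y\in B_{r_k/2}(x)$, some $i$, and some $l<k$.
\end{enumerate}
Otherwise $x$ is \emph{$k$-good}. Whether $x$ is $k$-bad depends only on the spins in $B_{2r_k}(x)$. If $x$ is $k$-good and $k\ge1$, then the $(k-1)$-bad points of $B_{r_k}(x)$ are covered by $M$ balls of radius $8r_{k-1}$.

\begin{lemma}\label{lem:rare}
For fixed $\delta$ and large $\beta$, we have $z(x\text{ is $k$-bad})\le r_k^{-400}$ for all $x$ and $k$.
\end{lemma}

\begin{proof}
For $k=0$ this follows from Lemma~\ref{lem:chess}. Let $k\ge1$. By Proposition~\ref{prop:annulus}, the event (b) has $z\le Ck\,r_k^2\,\ell_{k-1}^2\,r_k^{-500}\le r_k^{-490}$.

For (a), divide the values of $s_1$ and of $s_2$ into intervals of length $4r_{k-1}$. No two of the $M$ points share both intervals. So, in one of the two directions, they occupy at least $800$ intervals. Taking intervals of equal parity, we find $400$ of the points whose strips of half-width $2r_{k-1}$ are disjoint. For a given choice of such points, the event that all are $(k-1)$-bad has norm at most $r_{k-1}^{-400\cdot400}=r_k^{-3200}$ in that direction. By Lemma~\ref{lem:turn}, it has $z\le r_k^{-1600}$. There are at most $Cr_k^{800}$ choices, so (a) has $z\le Cr_k^{-800}$.
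\end{proof}

\begin{lemma}\label{lem:clean}
For small $\delta$ and large $\beta$, if $x$ is $k$-good, then $S_k$ has no point within distance $2/3$ of $x$.
\end{lemma}

\begin{proof}
Every face is within $2/3$ of a point of $\L$. For $k=0$ the claim follows from~\eqref{eq:taylor}, since $|\alpha|<\pi/3$ on the bonds of a triangle with $h_T<\delta$. Let $k\ge1$, assume the claim at all lower orders, and let $x$ be $k$-good.

\step1 (Small clusters are sparse) We show that, on every segment of length $\rho$ in $B_{r_k}(x)$,
\begin{equation}\label{eq:sparse}
\text{the mean of }|\alpha_l|^2\text{ is at most }v_l^2\qquad(0\le l<k).
\end{equation}
Let $\pi_l$ be the proportion of $l$-bad points on the segment. Let $\pi'_{l-1}$ be the proportion of its points within $4Md_l$ of an $(l-1)$-bad point. As $x$ is $k$-good, $\pi_{k-1}\le Cr_{k-1}/\rho=C/r_{k-1}$.

For $1\le l<k$, cut the segment into pieces of length between $r_l/4$ and $r_l/2$. A piece containing an $l$-good point has at most $Cd_l$ points counted in $\pi'_{l-1}$. The other pieces consist of $l$-bad points. Therefore
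\[
\pi_{l-1}\le\pi'_{l-1}\le\pi_l+Cd_l/r_l=\pi_l+Cr_{l-1}^{-47}.
\]
It follows that $\pi_l\le C/r_l$ for all $l<k$, and then that $\pi'_{l-1}\le Cr_{l-1}^{-47}$.

By the induction hypothesis, $|\alpha_l|$ vanishes at the points not counted in $\pi'_{l-1}$. So its mean square is at most $Cd_l^6r_{l-1}^{-47}=Cr_{l-1}^{-29}\le v_l^2$ for $l\ge1$. For $l=0$ it is at most $C\delta+C/r_0\le v_0^2$, by~\eqref{eq:taylor}. This proves~\eqref{eq:sparse}.

\step2 (The remaining charge is invisible to the test functions) Let $y\in B_{r_k/2}(x)$ and $g=g_{y,i}$. Since~\eqref{eq:sparse} holds and $E_{y,i,l}$ does not occur,
\[
\Big|\sum_{x'}\nabla^\perp g(x')\cdot\vec\alpha_l(x')\Big|\le C\ell_l^2v_l .
\]
By~\eqref{eq:test} and~\eqref{eq:sparse}, the error term in~\eqref{eq:parts} for $\gamma=\alpha_l$ is at most $Cv_l$. Using~\eqref{eq:curl}, we get
\begin{equation}\label{eq:small}
\Big|\sum_{F\in S_{k-1}}q(F)g_{y,i}(F)\Big|\le C\sum_{l<k}\ell_l^2v_l\le C\sqrt\delta+C\sum_{l\ge1}r_{l-1}^{-8}<1 .
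\end{equation}
The last inequality fixes $\delta$.

\step3 (Neutrality) By the induction hypothesis, $S_{k-1}\cap B_{r_k-1}(x)$ is covered by $M$ balls of radius $9r_{k-1}$. Let $K$ be a component of $S_{k-1}$ with a point within $2/3$ of $x$. Its diameter is at most $M(d_k+18r_{k-1})\le2Md_k$. It remains to prove that $K$ is neutral.

Let $F\in K$, and let $y\in\L$ be within $2/3$ of $F$. Each of the $M$ balls meets at most two of the $2M+1$ annuli $\{\rho_i\le|\,\cdot-y|\le\rho_{i+1}\}$. Hence one annulus contains no point of $S_{k-1}$. For this $i$, the sum in~\eqref{eq:small} is the total charge of the set $K_F$ of points of $S_{k-1}$ enclosed by the annulus. Being an integer, it is zero.

The set $K_F$ contains $F$ and has diameter at most $3\rho_i\le d_k$, so $K_F\subset K$. Its diameter is also smaller than its distance from $S_{k-1}\setminus K_F$. Any two sets with this property are nested or disjoint. The maximal sets $K_F$ therefore partition $K$ into neutral sets. So $K$ is a cluster of order $k$ and is deleted.
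\end{proof}

By the two lemmas, a given face belongs to $S_k$ with probability at most $r_k^{-400}$. Thus almost surely every vortex belongs to a cluster. If that cluster has order $k$ and diameter at least $R$, then the face lies in $S_{k-1}$ and $R\le2Mr_{k-1}^3$. Also $\beta\le r_{k-1}$. Summing $r_{k-1}^{-400}$ over these $k$ gives at most $(\beta+R)^{-100}$ for large $\beta$. This proves Theorem~\ref{thm:main}-i).

\section{Proof of Theorem~\ref{thm:main}-{\normalfont\em ii)}, {\normalfont\em iii)}, and {\normalfont\em iv)}}

For $l\ge1$, the probability that $\alpha_l(b)\ne0$ is at most $Cd_l^2r_{l-1}^{-400}$. Hence $\sum_{l\ge1}\alpha_l(b)$ is almost surely a finite sum, it vanishes with probability at least $1-\beta^{-100}$, and
\begin{equation}\label{eq:tail}
\sum_{l\ge1}\ell_l\,\la\alpha_l(b)^2\ra^{1/2}\le\beta^{-100}.
\end{equation}
By~\eqref{eq:curl}, the form $\alpha-\sum_{l\ge1}\alpha_l$ has zero curl. It is therefore the increment $\dd\psi$ of a function $\psi$ on $\K$. As each $\alpha_l$ with $l\ge1$ takes values in $2\pi\Z$, we can choose the additive constant so that $e^{\iota\psi}=u^3$. This is the lifting in iii).

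In this section $\beta$ is fixed, $o(1)$ refers to $\e\to0$, and for random variables it is understood in $L^2$. We write $\|A\|$ for the norm of $L^2(\R^2)$ and $\gamma(A_\e):=\sum_b\gamma(b)A_\e(b)$.

If $\xi$ is a stationary square-integrable field on $\L$ and $\varphi\in C_c^\infty(\R^2)$ has zero integral, then
\begin{equation}\label{eq:ergodic}
\e^2\sum_x\varphi(\e x)\xi(x)=o(1).
\end{equation}
This follows from the spectral theorem, since $\e^2\sum_x\varphi(\e x)e^{\iota k\cdot x}$ is bounded and tends to $0$ for every $k$. In a Taylor expansion of $A_\e(b)$ about the centre of its hexagon, the terms of order $\e^2$ are derivatives of $A$, and so have zero integral. Thus every stationary square-integrable form satisfies
\begin{equation}\label{eq:forms}
\gamma(A_\e)=\sum_x\e A(\e x)\cdot\vec\gamma(x)+o(1).
\end{equation}

\begin{lemma}\label{lem:current}
For every $A\in C_c^\infty(\R^2;\R^2)$,
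\[
\limsup_{\e\to0}\Big\la\big(j(A_\e)+\tfrac16\,\dd\psi(A_\e)\big)^2\Big\ra^{1/2}\le C\,\frac{\log\beta}\beta\,\|A\| .
\]
If $A=\nabla^\perp g$ with $g\in C_c^\infty(\R^2)$, then $\dd\psi(A_\e)=o(1)$.
\end{lemma}

\begin{proof}
We write
\[
j+\tfrac16\,\dd\psi=\kappa+\big(j-\kappa+\tfrac16\alpha\big)-\tfrac16\sum_{l\ge1}\alpha_l .
\]
The form $\kappa$ carries the chirality and is not small. However, it is a pure circulation around each triangle. So $\kappa(A_\e)$ is a sum over triangles of a bounded stationary field, multiplied by $\e^2\curl A+O(\e^3)$. It is $o(1)$ by~\eqref{eq:ergodic}.

For the other terms we use~\eqref{eq:forms} and Proposition~\ref{prop:L2}. The second term is bounded by $Ch_T$ thanks to~\eqref{eq:taylor}, and Lemma~\ref{lem:chess} applies. The third is controlled by~\eqref{eq:tail}.

For the last statement, $\sum_b\dd\psi(b)\big(g(\e F_b^l)-g(\e F_b^r)\big)=0$ by the first identity in~\eqref{eq:parts}. By Taylor expansion, \eqref{eq:ergodic}, and~\eqref{eq:forms}, this sum equals $-\frac2{\sqrt3}\,\dd\psi(A_\e)+o(1)$.
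\end{proof}

\subsection*{Stiffness}
Differentiating~\eqref{def:Ups} gives
\begin{equation}\label{eq:Ups}
\Upsilon_\e(A)=\sum_b\la-\cos\theta_b\ra A_\e(b)^2-\beta\operatorname{Var}\big(j(A_\e)\big).
\end{equation}
Translations and $\W$ together act transitively on unoriented bonds, so $\la-\cos\theta_b\ra=\frac12-\frac13\la h_T\ra$. Moreover $\sum_bA_\e(b)^2\to\frac{\sqrt3}2\|A\|^2$. The first term in~\eqref{eq:Ups} therefore tends to $\big(\frac{\sqrt3}4+O(\beta^{-1}\log\beta)\big)\|A\|^2$. If $A=\nabla^\perp g$, then Lemma~\ref{lem:current} bounds the second term by $C\beta^{-1}\log^2\beta\,\|A\|^2+o(1)$. This proves ii) for such fields.

Adding $\nabla\phi$ to $A$, with $\phi\in C_c^\infty(\R^2)$, does not change $\Upsilon_\e$. This follows from the DLR equations, by rotating each spin $u(y)$ through the angle $t\phi(\e y)$. The fields $\nabla^\perp g+\nabla\phi$ are dense in $L^2$. By~\eqref{eq:forms} and Proposition~\ref{prop:L2}, both terms of~\eqref{eq:Ups} are nonnegative quadratic forms bounded by $C\beta\|A\|^2+o(1)$. Thus ii) follows for all $A$ by approximation.

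We have $\vec\jmath=J$, and $\la J(x)\ra=0$ by symmetry. So $\la j(A_\e)\ra=o(1)$, and inserting ii) in~\eqref{eq:Ups} yields
\begin{equation}\label{eq:cov}
\limsup_{\e\to0}\Big|\beta\la j(A_\e)^2\ra-\frac{\sqrt3}4\|\Pi A\|^2\Big|\le C\,\frac{\log^2\beta}\beta\,\|A\|^2 .
\end{equation}

\subsection*{Spin waves}
Let $\varphi\ne0$ be as in iii), and write $\varphi=-\dv A$ with $A\in C_c^\infty(\R^2;\R^2)$. Then $\|\Pi A\|=\|\varphi\|_{\dot H^{-1}}$. After subtracting a field $\nabla^\perp g$, we may assume that $\|A\|\le2\|\Pi A\|$.

Let $m_b$ be the midpoint of $b$. Integrating by parts on a face with centre $F$, we find that the integral of $\nabla\hat\psi$ over it equals $\sum_{b\in\partial F}\dd\psi(b)(m_b-F)^\perp$. The two faces adjacent to $b$ contribute together $\dd\psi(b)(F_b^r-F_b^l)^\perp=\frac2{\sqrt3}\,\dd\psi(b)\,\vec b$. By~\eqref{eq:ergodic} and~\eqref{eq:forms},
\[
\int\hat\psi\big(\tfrac x\e\big)\varphi(x)\,\dd x=\int\e A(\e x)\cdot\nabla\hat\psi(x)\,\dd x=\frac2{\sqrt3}\,\dd\psi(A_\e)+o(1).
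\]
By Lemma~\ref{lem:current}, this equals $-4\sqrt3\,j(A_\e)$ up to an error of norm at most $C\beta^{-1}\log\beta\,\|A\|+o(1)$. Since $48\cdot\frac{\sqrt3}4=12\sqrt3$, statement iii) follows from~\eqref{eq:cov}.

\subsection*{Algebraic decay}
Let $\vartheta$ be the reflection in the horizontal axis, and let $X$ be the spins on that axis. If $F$ depends on the spins in the closed upper half-plane, then $\la F\,(F\circ\vartheta)\ra=\big\la\la F|X\ra^2\big\ra$ by Proposition~\ref{prop:markov}. Since $J_2(x)\circ\vartheta=-J_2(\vartheta x)$, for $s_1(x)=t\ge1$ we get
\[
G(t):=-\la J_2(0)J_2(\sqrt3\,te_2)\ra=\big\la\la J_2(x)|X\ra^2\big\ra\ge0 .
\]
By the Markov property and translation invariance, $G(t)$ is the squared norm of the conditional expectation of $J_2(0)$ given the spins in $\{s_1\le-t\}$. Hence $G$ is nonincreasing.

The second moment of $\sum_{t=1}^NJ_2(\sqrt3\,te_2)$ is nonnegative. Dividing it by $N$ and letting $N\to\infty$, we obtain $2\sum_{t\ge1}G(t)\le\la J_2(0)^2\ra$. By monotonicity, $G(t)\le C/t$.

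For the lower bound, fix a nonzero function $\phi\ge0$ in $C_c^\infty(\{x_2>1\})$. Put $A:=\phi\,e_2$ and $A':=-(\phi\circ\vartheta)e_2$. Let $\hat\phi$ be the Fourier transform of $\phi$ in the first variable. The kernel of $(-\Delta)^{-1}$ in these variables is $e^{-|k||x_2-x_2'|}/(2|k|)$, so
\[
\int\Pi A\cdot A'\,\dd x=\int_\R\frac{|k|}2\Big|\int_0^\infty e^{-|k|x_2}\hat\phi(k,x_2)\,\dd x_2\Big|^2\frac{\dd k}{2\pi}>0 .
\]
Let $\e=1/t$ and $F:=\sum_x\e\phi(\e x)J_2(x)$. By~\eqref{eq:forms}, $F=j(A_\e)+o(1)$ and $F\circ\vartheta=j(A'_\e)+o(1)$. Polarizing~\eqref{eq:cov}, we find that $\la F\,(F\circ\vartheta)\ra\ge c/\beta$, provided $\beta\ge\beta_0$ and $t$ is large. All points contributing to $F$ have $s_1\ge t$. Therefore
\[
\sqrt{c/\beta}\le\big\la\la F|X\ra^2\big\ra^{1/2}\le\sum_x\e\phi(\e x)\,G(t)^{1/2}\le Ct\,G(t)^{1/2}.
\]
This proves iv) and completes the proof of Theorem~\ref{thm:main}. \qed

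\end{document}
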